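# A Polylogarithmic Approximation for Graph Crossing Number in Low-Degree Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Minimum Crossing Number problem, the goal is to draw an $n$-vertex graph in the plane with as few crossings as possible. Chuzhoy, Makarychev and Sidiropoulos showed that a graph of maximum degree $\Delta$, given with $k$ edges whose deletion makes it planar, can be drawn efficiently with $O(\Delta^3k(\mathrm{OPT}+k))$ crossings. The best approximation ratio obtained since, due to Chuzhoy and Tan, is $2^{O((\log n)^{7/8}\log\log n)}\,\mathrm{poly}(\Delta)$.

We give a randomized $\mathrm{poly}(\Delta\log n)$-approximation. When the clockwise order of the edges at every vertex is prescribed, we obtain a polylogarithmic approximation for arbitrary degrees. We also show that, on general graphs, the problem is as hard to approximate as Min UnCut, up to a factor of 2.

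## 1 Introduction

A *drawing* of a graph $G$ represents its vertices by distinct points of the plane and its edges by curves joining these points. The *crossing number* $\mathrm{OPT}(G)$ is the least number of crossings between edges in a drawing of $G$. Minimum Crossing Number asks for a drawing that attains it. The problem is NP-hard [GJ83], and APX-hard even on cubic graphs [Cab13]. Throughout, $n$ is the number of vertices and $\Delta$ is the maximum degree.

The first algorithms were based on balanced separators [BL84, LR99, EGS02]. With the separators of [ARV09], they produce $\mathrm{poly}(\Delta)\log^2n\cdot(n+\mathrm{OPT})$ crossings.

Chuzhoy, Makarychev and Sidiropoulos [CMS11] started from a *planarizing set*, that is, a set of $k$ edges whose deletion leaves a planar graph. Their main theorem gives a drawing with $O(\Delta^3k(\mathrm{OPT}+k))$ crossings. Chimani and Hliněný [CH17] improved this to $O(\Delta k(\mathrm{OPT}+\log k)+k^2)$. Since $k$ may have to be as large as $\mathrm{OPT}$, both bounds are quadratic in general.

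For bounded degrees, the approximation ratio was later reduced to $\tilde O(n^{9/10})$ [Chu11], to $\tilde O(\sqrt n)$ [KS19], and to $O(n^{1/2-\epsilon})$ [CMT20]. The best result known to us is the randomized $2^{O((\log n)^{7/8}\log\log n)}\,\mathrm{poly}(\Delta)$-approximation of Chuzhoy and Tan [CT22].

### 1.1 Our Results

Our main result replaces the factor $k$ of [CMS11], and the subpolynomial factor of [CT22], by a polylogarithm. It needs no planarizing set.

**Theorem 1.** *There is an efficient randomized algorithm that draws any simple graph $G$ with at most $\mathrm{poly}(\Delta\log n)\cdot\mathrm{OPT}(G)$ crossings in expectation.*

As usual, repetition gives the same bound with high probability.

We prove the theorem through the following variant of the problem. An *instance* $I=(G,\Sigma)$ consists of a multigraph $G$ and a cyclic ordering of the edge-ends at every vertex. A drawing of $I$ must realize each ordering, either clockwise or counter-clockwise. We call this choice the *orientation* of the vertex, and write $\mathrm{cr}(I)$ for the least number of crossings.

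**Theorem 2.** *There is an efficient randomized algorithm that draws any instance $I$ with $m$ edges with at most $\mathrm{poly}(\log m)\cdot(\mathrm{cr}(I)+m)$ crossings in expectation.*

The factor in [CT22] is $2^{O((\log m)^{7/8}\log\log m)}$. Theorem 1 follows from Theorem 2 and a reduction of Chuzhoy, Mahabadi and Tan [CMT20]. We prove two further results that do not use this reduction.

**Prescribed orientations.** In an *oriented* instance, every ordering must be realized clockwise. This version was studied in [PSS11]. Here neither the degrees nor the additive term are an obstacle.

**Theorem 3.** *There is an efficient randomized $\mathrm{poly}(\log m)$-approximation algorithm for the crossing number of oriented instances with $m$ edges.*

**3-connected graphs.** In the setting at the heart of [CMS11], the dependence on the degree is explicit.

**Theorem 4.** *Given a simple 3-connected graph with a planarizing set of $k$ edges, we can efficiently find a drawing with at most $\Delta^2\,\mathrm{poly}(\log n)\cdot(\mathrm{OPT}+k)$ crossings in expectation.*

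**Hardness.** Min UnCut asks for a bipartition of the vertices of a graph that leaves as few edges as possible uncut.

**Theorem 5.** *An efficient $\alpha$-approximation for Minimum Crossing Number on general graphs yields an efficient $2\alpha$-approximation for Min UnCut.*

Under the Unique Games Conjecture, Min UnCut is NP-hard to approximate within any constant [KKMO07]. A recent preprint [OAI26], on which we do not rely, announces this unconditionally. So the ratio in Theorem 1 should not be expected to drop to an absolute constant.

We do not obtain a polylogarithmic ratio for unbounded degrees, and we do not decide whether bounded degrees admit a constant ratio. Our exponents of $\log n$ are large and unoptimized. For very small $k$ the bound of [CH17] remains better, and one can run both algorithms.

### 1.2 Our Techniques

We build a hierarchy of vertex sets of logarithmic depth, and choose a cyclic ordering of the edges leaving each set. This breaks the instance into *torsos*, one per set, whose drawings can be glued at no cost. The danger is that a loss at one level is multiplied again at the next. We avoid it by computing each ordering directly from the input, and comparing it directly with one optimal drawing.

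Suppose the edges leaving a set $A$ can be routed to a common vertex with low congestion, both inside and outside $A$. Take four of these edges, and join them in pairs by two independent random paths inside $A$. The parity of the number of vertices at which the paths pass through each other usually reveals whether the two pairs alternate around $A$. These noisy answers determine the ordering accurately enough.

Such sets cannot always be small and cover everything: the middle of a long tube cannot be routed around. We show that this is essentially the only obstruction. Once no further set can be collapsed, a Gomory–Hu tree of the torso is a path, and the torso is a chain of expanders. We draw it by three rounds of random contraction, keeping track only of the parities of crossings.

### 1.3 Other Related Work

Routers, and the splitting of an instance along an ordered cut, are taken from [CT22]. That paper also uses Gomory–Hu trees to isolate path-like structure. Hierarchies of well-linked sets go back to Räcke [Räc02].

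The parity moves we use are classical [vK32, Tut70], and contraction of evenly crossed edges appears in [PSS07]. Rounding a flow by choosing one outgoing edge per vertex is familiar from confluent flows [CRS03]. Sorting by scores is from [CFR06], and crossing lower bounds from routings go back to Leighton; see [KM04]. Theorem 5 combines the heavy-skeleton method of [Cab13] with the encoding of Min UnCut by flips used for tanglegrams [BBB+12].

**Organization.** Section 2 contains preliminaries. Section 3 proves Theorem 2, using a decomposition theorem proved in Appendix A. Section 4 derives Theorems 1, 3 and 4. Appendix B proves Theorem 5.

## 2 Preliminaries

Graphs may have loops and parallel edges. We write $\delta(S)$ for the set of edges with exactly one end in $S$, $w(X,Y)$ for the number of edges between disjoint sets $X$ and $Y$, and $\mathrm{vol}(S)$ for the sum of the degrees in $S$. An edge is *inside* $S$ if both its ends are in $S$. Logarithms are in base 2.

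Drawings are in general position. An edge may cross itself. Such points are not counted, since they can be removed by cutting out the loops they create.

**Contraction.** Given orientations of the vertices of a tree $T\subseteq G$, we can *contract* $T$. The orderings are merged in the usual way, and all other edges are kept, possibly as loops. A drawing of the contracted instance gives a drawing of $I$ with the same crossings, by expanding $T$ in a small disc.

A one-vertex instance can be drawn so that two loops cross once if their ends alternate, and not at all otherwise. Alternating loops cross an odd number of times in every drawing. In particular, contracting a spanning tree draws any connected instance with at most $m^2$ crossings.

**Collapsing.** Let $O$ be a cyclic ordering of $\delta(A)$. To *collapse* $A$, delete the edges inside $A$ and replace $A$ by one vertex with ordering $O$.

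Suppose we have drawings of the two instances obtained by collapsing $A$ and by collapsing $V\setminus A$, both with ordering $O$. On the sphere, remove a small disc around each new vertex and glue along the boundaries, reflecting one side if necessary. This gives a drawing of $I$, and the numbers of crossings add.

Let $\mathrm{dist}(O,O')$ be the crossing number of the instance with two vertices, joined by parallel edges, whose orderings are $O$ and $O'$. By gluing, replacing $O$ by $O'$ at a vertex increases the optimum by at most $\mathrm{dist}(O,O')$, and $\mathrm{dist}$ obeys the triangle inequality. If $O$ and $O'$ come from two linear orders, then $\mathrm{dist}(O,O')$ is at most the number of inversions between these.

**Routers.** The *congestion* of a flow is the largest amount it sends through an edge. Let $T$ be a multiset of vertices of a graph, called *tokens*, and let $K\ge1$. A *$K$-router* for $T$ is a distribution over a *center* vertex together with one walk from each token to the center, such that every edge is used at most $K$ times in expectation.

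An *inner router* for a set $A$ is a router in $G[A]$ for the inner ends of the edges of $\delta(A)$. An *outer router* is a router in $G\setminus A$ for their outer ends. We use three facts.

- **(R1)** If $T$ has a $K$-router, then $\min(|T\cap S|,|T\setminus S|)\le K|\delta(S)|$ for every $S$. Indeed, all tokens on the side without the center must cross the cut.
- **(R2)** Suppose $T$ has a $K$-router, and each token of $T'$ can send one unit of flow to $T$ with congestion $\kappa$, each token of $T$ receiving at most $\rho$. Then $T'$ has a $(\kappa+\rho K)$-router: follow a random flow path, and then the walk of the token it reaches.
- **(R3)** Given $T$ with $|T|\le 2m$ and $0<\alpha<1$, we can efficiently find either a set $S$ with $|\delta(S)|<\alpha\min(|T\cap S|,|T\setminus S|)$, or an efficiently samplable $O(\alpha^{-1}\log m)$-router. This is the flow–cut theorem of Leighton and Rao [LR99], with demand $1/|T|$ between every two tokens and a uniformly random token as the center.

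**Spiders.** Fix a drawing $\varphi$ and a set $A$. For $e\in\delta(A)$, let $t_e$ be a point of $e$ very close to its end in $A$. Given a sample of an inner router, draw a curve from each $t_e$ along $e$ into $A$, and then alongside its walk to the center.

Whenever two of these curves cross, exchange their tails. Whenever one crosses itself, cut out the loop. Each step removes a crossing among the curves and creates no crossing with anything else. We end with curves that meet only at the center, which we call an *inner spider*. An *outer spider* is obtained in the same way from an outer router, with curves leaving the points $t_e$ in the opposite direction. Each spider defines a cyclic ordering of $\delta(A)$ at its center.

**Observation 6.** *Let $A_1,\dots,A_r$ be disjoint sets with inner $K$-routers. Replacing them in $\varphi$ by independent inner spiders gives a drawing of the collapsed instance, with the orderings defined by the spiders. Each crossing of $\varphi$ produces at most $K^2$ crossings in expectation.*

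*The same holds if we also collapse the complement of a set $B\supseteq\bigcup_j A_j$ along an independent outer spider of $B$, sampled from a $K$-router. In that case, only crossings that involve an edge inside $B$ contribute.*

**Proof.** Every new crossing lies near a crossing of two edges $a,b$ in $\varphi$. If $a$ and $b$ are followed by the same spider, none arises. Otherwise their number is at most the product of the numbers of curves following $a$ and $b$. These two numbers are independent, and each has expectation at most $K$. The edges not inside $B$ are followed only by the outer spider. ∎

## 3 Proof of Theorem 2

We may assume that $G$ is connected and, after subdividing loops, loopless. Let $\Lambda=\log m+3$.

**Definition.** A *hierarchy* is a laminar family $\mathcal F$ containing $V$, in which each set $B$ with $|B|\ge2$ is partitioned into *children* of size at most $|B|/2$. The *torso* $\Gamma_B$ is the graph obtained by collapsing every child of $B$ and, if $B\ne V$, collapsing $V\setminus B$ to a vertex $x_B$.

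**Definition.** A connected loopless graph $\Gamma$ is *$K$-tame* if its vertices are partitioned into *cells* $Z_1,\dots,Z_L$, with nonempty *cores* $Q_i\subseteq Z_i$, such that:

- **(T1)** the edge-ends at $Q_i$, meaning $\deg(z)$ tokens at each $z\in Q_i$, have a $K$-router in $\Gamma[Q_i]$;
- **(T2)** $|\delta(Z_1\cup\dots\cup Z_i)|\le K\cdot w(Q_i,Q_{i+1})$ for all $i<L$;
- **(T3)** there is a flow of congestion $K$ in which each vertex $z$ outside the cores sends $\deg(z)$ units to the cores.

The proof rests on the next two theorems. The first is proved in Appendix A and the second in Section 3.3.

**Theorem 7.** *For some $K=\mathrm{poly}(\Lambda)$, we can efficiently compute a hierarchy with the following properties. Every set $A\ne V$ with $|A|\ge2$ has an efficiently samplable inner $K$-router, and an outer $K$-router. Every torso is $K$-tame, and its cells and cores are computed.*

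**Theorem 8.** *Given an instance $I$ on a $K$-tame graph with $m$ edges, together with its cells and cores, we can efficiently find a drawing with at most $\mathrm{poly}(K)(\mathrm{cr}(I)+m)$ crossings in expectation.*

### 3.1 The Algorithm

Fix an optimal drawing $\varphi$ of $I$. Let $\chi(A)$ be the number of its crossings that involve an edge inside $A$, and let $m(A)$ be the number of edges with an end in $A$. Each vertex lies in at most $\Lambda$ non-singleton sets of $\mathcal F$. Summing over those sets,
$$\sum_A\big(\chi(A)+m(A)\big)\le2\Lambda(\mathrm{cr}(I)+m).\tag{1}$$

For the analysis only, sample independently an inner and an outer spider for every non-singleton $A\neq V$. Let $O_A^{\rm in}$ and $O_A^{\rm out}$ be their orderings. The next lemma is proved in Section 3.2.

**Lemma 9.** *Using only $\Sigma$ and the inner router, we can efficiently compute a random ordering $O_A$ of $\delta(A)$ with $\mathbf E\,\mathrm{dist}(O_A,O_A^{\rm out})=O(K^2)(\chi(A)+m(A))$.*

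The algorithm computes the hierarchy and the orderings $O_A$. It turns each torso $\Gamma_B$ into an instance $I_B$, in which a singleton child keeps its ordering, any other child $A$ gets $O_A$, and $x_B$ gets $O_B$. It draws each $I_B$ by Theorem 8 and glues the drawings together.

The two spiders of $A$ together form a drawing of a two-vertex instance. Hence $\mathbf E\,\mathrm{dist}(O_A^{\rm in},O_A^{\rm out})\le K^2\chi(A)$, and the bound of Lemma 9 also holds for $O_A^{\rm in}$.

By Observation 6, $\Gamma_B$ can be drawn with the orderings $O_A^{\rm in}$ and $O_B^{\rm out}$ and at most $K^2\chi(B)$ expected crossings. Replacing these orderings by the computed ones gives
$$\mathbf E\,\mathrm{cr}(I_B)\le O(K^2)\sum_{A}\big(\chi(A)+m(A)\big),$$
where $A$ ranges over $B$ and its non-singleton children. The instance $I_B$ has at most $m(B)$ edges. By Theorem 8 and (1), the glued drawing has at most $\mathrm{poly}(\Lambda)(\mathrm{cr}(I)+m)$ crossings in expectation. This proves Theorem 2.

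### 3.2 Proof of Lemma 9: Recovering the Orderings

Let $s=|\delta(A)|$. If $s\le4$, any ordering will do, so assume $s\ge5$.

**Queries.** A query consists of distinct edges $e,f,g,h\in\delta(A)$. It asks whether $\{e,f\}$ separates $\{g,h\}$ in $O_A^{\rm out}$.

To answer it, sample the inner router, and shorten the union of the walks of $e$ and $f$ to a path $P$. Obtain a path $P'$ for $g$ and $h$ from an independent sample. Extend the paths by the ends of the four edges. Two edge-disjoint paths are *transversal* at a common vertex if their edge-ends alternate in its ordering. This does not depend on the orientation of the vertex.

If $P$ and $P'$ share an edge, answer arbitrarily. Otherwise answer "yes" exactly when they are transversal at an odd number of vertices.

Let $\gamma_e$ be the curve of the outer spider starting at $t_e$. The answer is correct unless one of the following occurs:

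1. $P$ and $P'$ share an edge, or contain two edges that cross in $\varphi$;
2. $P$ crosses $\gamma_g$ or $\gamma_h$, or $P'$ crosses $\gamma_e$ or $\gamma_f$.

Indeed, the closed curves $P\cup\gamma_e\cup\gamma_f$ and $P'\cup\gamma_g\cup\gamma_h$ cross an even number of times. If neither event occurs, they cross only at the transversal vertices, and at the center of the spider when the pairs are separated.

Suppose first that $e,f,g,h$ are independent and uniform. Then $P$ and $P'$ are independent, and each uses a given edge with probability at most $2K/s$. So the first event has probability at most $(2K/s)^2(m(A)+2\chi(A))$.

The outer spider has at most $K\chi(A)$ expected crossings with edges inside $A$. Each of them lies on both $P$ and $\gamma_g$ with probability at most $2K/s^2$. The other three cases of the second event are symmetric.

The four edges are distinct with constant probability. Hence a uniformly random query is answered incorrectly with probability at most
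$$\theta=O(K^2)(\chi(A)+m(A))/s^2 .$$

**Sorting.** Choose distinct pivots $p,q,r\in\delta(A)$ uniformly at random. Let $\prec$ be the linear order obtained by reading $O^{\rm out}_A$ from $p$, in the direction in which $q$ precedes $r$.

For each pair $e,f$ of non-pivots, ask all 15 queries within $\{p,q,r,e,f\}$. Two elements of a cyclic ordering are adjacent exactly when no pair separates them. So correct answers determine the ordering of these five edges up to reversal, and hence whether $e\prec f$. Guess accordingly. Guess arbitrarily if the answers are inconsistent, and for all pairs containing a pivot.

For a random pair $e,f$, each of the 15 queries is uniformly distributed. The number $N$ of wrong guesses therefore satisfies $\mathbf E N=O(\theta s^2+s)$.

Let $\mathrm{score}(e)$ be the number of guessed predecessors of $e$, and $\mathrm{rank}(e)$ the true number. Then $\sum_e|\mathrm{score}(e)-\mathrm{rank}(e)|\le2N$. Sort the edges by score into positions $\mathrm{pos}(e)\in\{0,\dots,s-1\}$, and let $O_A$ be the resulting cyclic ordering.

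Sorting minimizes $\sum_e|\mathrm{pos}(e)-\mathrm{score}(e)|$ over all bijections, so $\sum_e|\mathrm{pos}(e)-\mathrm{rank}(e)|\le4N$. The number of inversions between two orders is at most this total displacement [DG77]. Thus $\mathrm{dist}(O_A,O_A^{\rm out})\le4N$. Since $s\le m(A)$, the lemma follows. ∎

### 3.3 Proof of Theorem 8: Drawing Tame Graphs

A pair of distinct edges is *odd* in a drawing if they cross an odd number of times. Let $\mathrm{ocr}(I)\le\mathrm{cr}(I)$ be the least number of odd pairs in a drawing of $I$. By Section 2, we can draw a one-vertex instance with $\mathrm{ocr}(I)$ crossings. We will contract the graph to one vertex while controlling $\mathrm{ocr}$.

A drawing defines a symmetric bilinear form on $\mathbb Z_2^E$, where $\langle a,b\rangle=1$ for edges $a,b$ exactly when they form an odd pair. We identify edge sets with vectors. Note that $\langle R,R\rangle=0$ for all $R$.

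**Lemma 10.** *Fix a drawing, with form $\langle\cdot,\cdot\rangle$.*

*(a) Assign a vector $R_z\in\mathbb Z_2^E$ to each vertex $z$, and let $\hat e=e+R_u+R_v$ for every edge $e=uv$. Let $T$ be a forest with $\hat a=0$ for all $a\in T$. Contract $T$ using the orientations in the drawing. The result has a drawing in which distinct edges $e,f$ cross with parity $\langle\hat e,\hat f\rangle$.*

*(b) For any vertex set $S$, we can reverse the orientations of exactly the vertices in $S$, while changing only the parities of pairs of edges of $\delta(S)$.*

**Proof.** Let $d_z(e)\in\mathbb Z_2$ count the ends of $e$ at $z$. Pulling a thin finger of an edge $f$ over $z$ adds $d_z(e)$ to the parity of each pair $(e,f)$, and preserves all clockwise orders. So for any $g:E\to\mathbb Z_2$, we can add $d_z(e)g(f)+d_z(f)g(e)$ to the parities of all pairs $(e,f)$.

(a) Introduce the vectors $R_z$ one at a time. If the current parities are $\langle\hat e,\hat f\rangle$, use $g(f)=\langle R_z,\hat f\rangle$. Since $\langle R_z,R_z\rangle=0$, the parities become $\langle\hat e+d_z(e)R_z,\ \hat f+d_z(f)R_z\rangle$.

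At the end, each $a\in T$ crosses every other edge evenly. Contract $a$ by sliding one of its ends along it, extending the edges at that end in parallel. Each extension crosses every edge evenly, and two extensions cross twice at each self-crossing of $a$. No parity changes, so we can repeat this for all of $T$.

(b) A half-twist near $z$ reverses its orientation and adds $d_z(e)d_z(f)$ to the parities. Do this for all $z\in S$. Then, for each unordered pair of distinct $z,z'\in S$, use fingers to add $d_z(e)d_{z'}(f)+d_z(f)d_{z'}(e)$. The total change is $\big(\sum_{z\in S}d_z(e)\big)\big(\sum_{z\in S}d_z(f)\big)$, which vanishes unless $e,f\in\delta(S)$. ∎

We also use the following standard fact.

**Three curves.** *Three curves from $z$ to $r$ have an even total number of crossings with one another if and only if their clockwise orders at $z$ and $r$ are opposite.*

This is clear for disjoint curves. Deforming a curve preserves the parity, even when it passes over $z$ or $r$. Exchanging two adjacent ends changes the parity and reverses one of the two orders.

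**Lemma 11.** *Let $I$ have $m$ edges, let $\eta\ge1$, and let $Y_j$ be disjoint vertex sets with roots $r_j\in Y_j$, containing no isolated non-root vertex. Suppose that in each $G[Y_j]$ there is a flow of congestion $\eta$ in which every $z\ne r_j$ sends $\deg(z)$ units to $r_j$. Then we can efficiently choose random orientations and spanning trees of the sets $Y_j$ so that the contracted instance $I'$ satisfies*
$$\mathbf E\,\mathrm{ocr}(I')=O(\eta^4)(\mathrm{ocr}(I)+m).$$

**Proof.** Compute such flows and make them acyclic. Consider the random walk that leaves each vertex along an outgoing edge chosen with probability proportional to its flow. It follows a path to the root. Let $p_z(a)$ be the probability that the walk from $z$ uses $a$. By induction in topological order, $\sum_z\deg(z)p_z(a)$ equals the flow on $a$, so
$$\sum_z\deg(z)\,p_z(a)\le\eta.\tag2$$
Fix a drawing with $N=\mathrm{ocr}(I)$ odd pairs.

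*Orientations.* Orient each root arbitrarily. For every other $z\in Y_j$, sample three independent walks from $z$. If two of them share an edge, orient $z$ arbitrarily. Otherwise count the transversal meetings between the walks at their inner vertices. Orient $z$ so that the clockwise orders of the walks at $z$ and $r_j$ are opposite if this count is even, and equal if it is odd.

By the fact on three curves, the orientation of $z$ relative to $r_j$ agrees with the drawing, unless two of the walks share an edge or contain an odd pair. This has probability at most $3\sum_{(a,b)}p_z(a)p_z(b)$, where $(a,b)$ ranges over the $m+2N$ ordered pairs that are equal or odd.

Reverse each disagreeing vertex $z$ in the drawing, creating at most $\deg(z)^2$ odd pairs. By (2), $\sum_z\deg(z)^2p_z(a)p_z(b)\le\eta^2$. So the new drawing has $N_1$ odd pairs, where $\mathbf EN_1=O(\eta^2)(N+m)$. On each $Y_j$ its orientations are either the chosen ones or all their reverses, and both give the same contracted ordering. Condition on this drawing.

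*Trees.* Each non-root vertex of $Y_j$ independently picks one outgoing edge, as the walk would. These edges form a spanning tree of $Y_j$. Let $R_z$ be the tree path from $z$ to its root, with $R_z=0$ outside $\bigcup_jY_j$. Apply Lemma 10(a) and expand $\langle\hat e,\hat f\rangle$. The number of odd pairs is at most
$$N_1+\sum_z\deg(z)\,\big|\{f:\langle R_z,f\rangle=1\}\big|+\sum_{z,z'}\deg(z)\deg(z')\,\mathbf 1\big[\langle R_z,R_{z'}\rangle=1\big].$$
By (2), the middle term has expectation at most $2\eta N_1$.

For the last term, let $C=R_z\cap R_{z'}$. Since $\langle C,C\rangle=0$,
$$\langle R_z,R_{z'}\rangle=\langle R_z\setminus C,\,R_{z'}\rangle+\langle R_{z'}\setminus C,\,C\rangle .$$
If this equals 1, there is an odd pair $(a,b)$ with $a\in R_z\setminus R_{z'}$ and $b\in R_{z'}$, or with the roles of $z$ and $z'$ exchanged.

Given $R_{z'}$, the path $R_z$ evolves as an independent walk until it meets $R_{z'}$, and follows $R_{z'}$ afterwards. Therefore
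$$\Pr[a\in R_z\setminus R_{z'},\ b\in R_{z'}]\le p_z(a)\,p_{z'}(b).$$
By (2), the last term has expectation $O(\eta^2N_1)$. ∎

We now prove Theorem 8. Let $M_i=\mathrm{vol}(Q_i)$. A vertex of $Q_i$ is a *hub* if its degree is at least $M_i/(480K^2)$.

**Step 1: Cores without a hub.** Let $Q_i$ have no hub. In an optimal drawing of $I$, let $\chi_i$ count the crossings between two edges inside $Q_i$. We claim that $M_i^2\le240K^2\chi_i$.

Choose five of the $M_i$ tokens independently and uniformly. Join each two by a walk through the center, using a fresh sample of the router from (T1) each time. This maps $K_5$ into $\Gamma[Q_i]$, and the walks for two disjoint edges of $K_5$ are independent.

Each walk uses a given edge with probability at most $2K/M_i$. So it visits a given vertex $z$ with probability at most $4K\deg(z)/M_i$. Two independent walks thus share a vertex with probability at most $16K^2\sum_{z\in Q_i}\deg(z)^2/M_i^2<1/30$. With probability at least $1/2$, all 15 pairs of disjoint edges of $K_5$ get vertex-disjoint walks.

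Every continuous map of $K_5$ to the plane makes two disjoint edges meet [vK32, Tut70]. In that event, then, one of the 15 pairs of walks contains a crossing. Hence $15\cdot2\chi_i(2K/M_i)^2\ge1/2$, proving the claim.

Collapse every core without a hub, using arbitrary orderings, to get an instance $I_1$. Draw the complementary instance of each such core with at most $M_i^2$ crossings, to be glued back at the end. By the claim, these drawings cost $O(K^2)\,\mathrm{cr}(I)$ in total. By Observation 6, and since two orderings of $\delta(Q_i)$ are at distance at most $M_i^2$, we also have $\mathrm{cr}(I_1)=O(K^2)\,\mathrm{cr}(I)$.

**Step 2: Cores with a hub.** In each remaining core, send every token to the center of the router, and then back along the walk of a uniformly random token at a hub. This gives a flow to the hub of congestion at most $K+480K^3$. Contract these cores by Lemma 11. Now every core $Q_i$ is a single vertex $u_i$.

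**Step 3: The chain.** Let $F_i$ be the set of edges between $u_i$ and $u_{i+1}$. Let $C_i=\delta(Z_1\cup\dots\cup Z_i)$, so that $1\le|C_i|\le K|F_i|$. Fix a drawing of the current instance with the least number $N$ of odd pairs, and let $N_i$ count those within $F_i$.

Orient $u_1$ arbitrarily. For $i=1,\dots,L-1$, sample three edges of $F_i$ independently and uniformly. If they are distinct, orient $u_{i+1}$ so that their clockwise orders at $u_i$ and $u_{i+1}$ are opposite. Otherwise orient it arbitrarily.

By the fact on three curves, this relative orientation disagrees with the drawing with probability at most $3(|F_i|+2N_i)/|F_i|^2$. When it does, apply Lemma 10(b) to $Z_{i+1}\cup\dots\cup Z_L$. This creates at most $|C_i|^2$ odd pairs and affects no other consecutive pair of the $u_j$. The resulting drawing has $N'$ odd pairs, where $\mathbf EN'=O(K^2)(N+m)$.

Next choose $a_i\in F_i$ independently and uniformly, and contract the path $a_1,\dots,a_{L-1}$. Apply Lemma 10(a) with $R_z=a_1+\dots+a_{j-1}$ for **every** $z\in Z_j$. Then $\hat e=e+\sum_{i:\,e\in C_i}a_i$, and in particular $\hat a_i=0$. The number of odd pairs is at most
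$$N'+\sum_i|C_i|\,\big|\{f:\langle a_i,f\rangle=1\}\big|+\sum_{i\ne j}|C_i||C_j|\,\mathbf 1[\langle a_i,a_j\rangle=1].$$
Its expectation is at most $(1+2K+2K^2)N'$.

**Step 4: The remaining vertices.** All cores now form a single vertex. By (T3), Lemma 11 applies to the whole graph, with this vertex as the root and $\eta=K$.

We obtain a one-vertex instance whose expected $\mathrm{ocr}$ is at most $\mathrm{poly}(K)(\mathrm{cr}(I)+m)$. Draw it, undo the contractions, and glue back the drawings from Step 1. ∎

## 4 Improved Algorithms for General Graphs

We use the following reduction.

**Theorem 12** ([CMT20, Theorem 1.3]). *Given a graph $G$, one can efficiently compute an instance $I$ such that both its number of edges and $\mathrm{cr}(I)$ are at most $\mathrm{OPT}(G)\cdot\mathrm{poly}(\Delta\log n)$. Any drawing of $I$ with $X$ crossings can be efficiently turned into a drawing of $G$ with at most $(X+\mathrm{OPT}(G))\cdot\mathrm{poly}(\Delta\log n)$ crossings.*

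**Proof of Theorem 1.** Apply Theorem 2 to this instance. Since $\mathrm{OPT}(G)\le n^4$, the logarithm of its size is $O(\log n)$. ∎

The next two proofs remove the additive term of Theorem 2 by scaling. For a loopless oriented instance $I$ with $m$ edges, let $I^*$ replace each edge by $m$ parallel copies. The copies are consecutive at both ends, in opposite clockwise orders.

From a drawing of $I^*$, keep one uniformly random copy of each edge. Each crossing survives with probability at most $1/m^2$. The additive term for $I^*$ is $m^2$, so it becomes 1.

**Proof of Theorem 3.** We first check that Theorem 2 holds for oriented instances.

- An ordering of $\delta(A)$ is now clockwise at the vertex representing $A$, and counter-clockwise at the vertex representing its complement. Gluing then needs no reflection, and $\mathrm{dist}$ is defined with the same convention.
- In Section 3.2, a query counts the transversal meetings with signs. Two closed curves have signed intersection number zero. So outside the same two bad events, the answer also gives the direction in which two separated pairs alternate. The five-edge test then determines the directed cyclic order, and we read $\prec$ from $p$ in the prescribed direction.
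- In Section 3.3, we use the given orientations instead of choosing them. Lemma 10(b) is no longer needed, and Lemma 10(a) preserves clockwise orders.

Now subdivide loops. If $\mathrm{cr}(I)=0$, which Euler's formula detects, output the planar drawing. Otherwise, drawing copies in parallel shows that $\mathrm{cr}(I^*)\le m^2\,\mathrm{cr}(I)$. Drawing $I^*$ and sampling gives at most $\mathrm{poly}(\log m)(\mathrm{cr}(I)+1)$ expected crossings. ∎

**Proof of Theorem 4.** Let $E^*$ be the planarizing set and $H=G\setminus E^*$. We may assume that $G$ is not planar. After returning some edges of $E^*$ to $H$, we may also assume that $H$ is connected. Let $\varphi$ be an optimal drawing of $G$.

By [CMS11, Section 3.1 and Appendix B], we can efficiently find a planar drawing $\psi$ of $H$ with two properties.

1. Only $O(\mathrm{OPT}+k)$ vertices of degree at least 3 in $H$ are *irregular*, meaning that their orderings in $\psi$ and $\varphi|_H$ differ even up to reversal.
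2. Only $O(\Delta(\mathrm{OPT}+k))$ edges of $H$ join two regular vertices of degree at least 3, exactly one of which has opposite orientations in $\psi$ and $\varphi|_H$.

Extend the clockwise orders of $\psi$ arbitrarily to $G$, obtaining $I$. Call a vertex *special* if it is irregular or is an end of an edge of $E^*$. Since $G$ is 3-connected, all vertices of degree at most 2 in $H$ are special.

Redraw $\varphi$ near each special vertex so that it has the prescribed order, adding at most $\Delta^2$ crossings each time. Every vertex now has its prescribed ordering up to reversal, and only $O(\Delta(\mathrm{OPT}+k))$ edges have ends with different orientations.

Regard $I^*$ as an unoriented instance, and draw the copies of each edge in parallel. Each edge whose ends have different orientations needs a half-twist, with fewer than $m^2$ crossings. Thus $\mathrm{cr}(I^*)=O(m^2\Delta^2(\mathrm{OPT}+k))$. Apply Theorem 2 to $I^*$ and sample. ∎

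## Appendix A: Proof of Theorem 7

We build the hierarchy from the top down, using the parameters
$$K_{\rm in}=O(\Lambda^2),\qquad \varepsilon=\frac1{4\Lambda(K_{\rm in}+1)},\qquad K_{\rm pole}=O(\Lambda^2/\varepsilon),\qquad K_{\rm cap}=O(K_{\rm pole}),$$
$$K_{\rm out}=K_{\rm in}+(K_{\rm in}+1)(K_{\rm cap}+1)K_{\rm in}.$$
None of them depends on the level of the hierarchy.

**Lifting.** We use the following observation twice. Suppose $J'$ arises from a graph $J$ by collapsing disjoint sets outside $S$, each with an inner $K$-router. If $S$ has an outer $K'$-router in $J'$, then it has an outer $(K'+1)K$-router in $J$.

To see this, sample each inner router once. Whenever a walk starts in, enters or leaves a collapsed set by an edge $e$, insert the walk of $e$ or its reverse. Each edge $e$ causes at most $K'+1$ insertions into that set in expectation, independently of the inner sample.

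### A.1 Splitting a Set

**Lemma 13.** *Let $\emptyset\ne S\subsetneq V$ have an outer $K_{\rm out}$-router. We can efficiently partition $S$ into sets $A$, each with a samplable inner $K_{\rm in}$-router and an outer $K_{\rm out}$-router, such that $\sum_A|\delta(A)|\le\Lambda|\delta(S)|$.*

**Proof.** Start with the single piece $S$. For a piece $P$, apply (R3) in $G[P]$ to the inner ends of $\delta(P)$, with $\alpha=1/(4\Lambda)$. If we get a router, keep $P$. Otherwise we get a cut of size $c<\alpha\min(|T_1|,|T_2|)$ that divides $\delta(P)$ into $T_1$ and $T_2$.

In that case, attach a source to $G[P]$ by the edges of $T_1$ and a sink by the edges of $T_2$. Split $P$ along a minimum source–sink cut $(P_1,P_2)$, whose value is at most $c$.

A maximum family of edge-disjoint source–sink paths uses every edge of this cut, and each path crosses it once. So the edges between $P_1$ and $P_2$ extend, by edge-disjoint paths in $P_2$, to distinct edges of $\delta(P)\cap\delta(P_2)$. Continuing with the outer router of $P$ gives an outer $K_{\rm out}$-router for $P_1$. The same holds for $P_2$.

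Let $t_j=|\delta(P)\cap\delta(P_j)|$, so that $t_j\ge|T_j|-c\ge|T_j|/2$. Let $t=\min(t_1,t_2)$ and $c'=w(P_1,P_2)\le t/(2\Lambda)$. The function $f(d)=d\log(2d)$, with $f(0)=0$, has increments between 1 and $\Lambda$ on $\{0,\dots,m\}$. Also $f(t_1)+f(t_2)\le f(t_1+t_2)-t$. Hence
$$f(t_1+c')+f(t_2+c')\le f(t_1+t_2).$$
So $\sum_Pf(|\delta(P)|)$ never increases, and $\sum_A|\delta(A)|\le f(|\delta(S)|)\le\Lambda|\delta(S)|$. ∎

### A.2 Caps

Fix a set $B$ with $|B|\ge2$. Either $B=V$, or $B$ has an inner $K_{\rm in}$-router and an outer $K_{\rm out}$-router. In both cases $G[B]$ is connected.

We maintain a partition of $B$, initially into singletons. Each non-singleton part has size at most $|B|/2$, a samplable inner $K_{\rm in}$-router and an outer $K_{\rm out}$-router.

Let $\Gamma$ be the current torso, and let $H=\Gamma\setminus\{x_B\}$, with $H=\Gamma$ if $B=V$. We identify a set $S\subseteq V(H)$ with the union of its parts. We write $\partial(S)=|\delta_H(S)|$, but measure $\mathrm{vol}(S)$ by degrees in $\Gamma$.

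**Definition.** A set $S\subseteq V(H)$ is *light* if it contains at most half of the vertices of $B$, and the ends of at most half of the edges of $\delta(B)$. A nonempty light set is a *cap* if $\partial(S)\le2\varepsilon\,\mathrm{vol}(S)$ and $S$ has an outer $K_{\rm cap}$-router in $H$.

**Lemma 14.** *Given a cap $S$, we can efficiently replace the parts in $S$ by new valid parts so that the sum of $|\delta_G(A)|$ over all parts $A$ decreases.*

**Proof.** We first show that $S$ has an outer $K_{\rm out}$-router in $G$. By lifting, it has an outer $(K_{\rm cap}+1)K_{\rm in}$-router in $G[B]$. It remains to route the edges of $\delta(B)$ that have an end in $S$.

For each such edge $e$, choose a uniformly random edge $e'\in\delta(B)$ with no end in $S$. Since $S$ is light, each $e'$ is chosen at most once in expectation. Route $e$ as follows.

1. Go from $e$ to $e'$ through the center of the outer router of $B$, and enter $B$ along $e'$.
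2. Follow the inner router of $B$ from $e'$, through its center, towards $e$. Stop just before first entering $S$.
3. We are now at the outer end of an edge of $\delta_H(S)$. Follow the walk of that edge in the lifted router.

In the first two stages, each walk of a router of $B$ is used at most once in expectation. So edges of $G\setminus B$ are used at most $K_{\rm out}$ times, and edges of $\delta(B)$ at most once. The second stage uses each edge at most $K_{\rm in}$ times, and brings at most $K_{\rm in}$ tokens to each edge of $\delta_H(S)$. Edges inside $B\setminus S$ are therefore used at most $K_{\rm in}+(K_{\rm in}+1)(K_{\rm cap}+1)K_{\rm in}=K_{\rm out}$ times. In particular, the congestion does not grow with the level.

Now apply Lemma 13 to $S$. The new parts are small enough, since $S$ is light. By (R1) and lightness, at most $K_{\rm in}\partial(S)$ edges of $\delta(B)$ have an end in $S$. The new parts thus contribute at most
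$$\Lambda(K_{\rm in}+1)\,\partial(S)\le\mathrm{vol}(S)/2$$
to the sum, whereas the old ones contributed $\mathrm{vol}(S)$. ∎

### A.3 Finding a Cap or a Tame Structure

**Lemma 15.** *We can efficiently find either a cap, or cells and cores showing that $\Gamma$ is $\mathrm{poly}(\Lambda)$-tame.*

Theorem 7 follows. We apply Lemmas 15 and 14 alternately, at most $2m$ times, until the torso is tame. We then take the parts as the children of $B$ and recurse. It remains to prove Lemma 15.

**Step 1: Poles.** A *pole* is a nonempty set $U\subseteq V(H)$ with $\partial(U)\le\varepsilon\,\mathrm{vol}(U)$, whose edge-ends in $\Gamma$ have a $K_{\rm pole}$-router in $H[U]$. We build a family of disjoint poles.

Suppose some set $D$ disjoint from the current poles has $\partial(D)<\frac\varepsilon3\mathrm{vol}(D)$. A minimum cut computation finds such a set if one exists. Split $D$ recursively by (R3), with the edge-ends as tokens and $\alpha=\varepsilon/(3\Lambda)$, until every piece has a router.

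Charge each cut to the tokens on its smaller side. Each token is charged at most $\Lambda$ times, so at most $\frac\varepsilon3\mathrm{vol}(D)$ edges are cut. The values $\partial$ of the pieces then sum to at most $\varepsilon\,\mathrm{vol}(D)$. Some piece is therefore a pole, and we add it to the family.

Since $\partial(V(H))=0$, we find at least one pole. When the process stops,
$$\mathrm{vol}(D)\le(3/\varepsilon)\,\partial(D)\quad\text{for every $D$ disjoint from the poles.}\tag3$$

**Step 2: Cells.** Collapse each pole in $H$ to get $H'$. By lifting, a union $S$ of vertices of $H'$ with an outer $O(1)$-router in $H'$ has an outer $K_{\rm cap}$-router in $H$. This fixes $K_{\rm cap}$.

Run the Gomory–Hu procedure [GH61] on $H'$, with the poles as terminals. It gives a tree on the poles, and a partition into cells with one pole in each. For every tree edge $UU'$, the union of the cells on the side of $U$ defines a minimum $U$–$U'$ cut. By Menger's theorem, the edges of this cut extend to edge-disjoint paths to $U$ on one side, and to $U'$ on the other.

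Suppose there are at least two poles, and let $Z$ be the cell of a leaf $U$. Then $\partial(Z)\le\partial(U)\le\varepsilon\,\mathrm{vol}(Z)$, and $Z$ has an outer 1-router in $H'$. If $Z$ is light, it is a cap and we are done.

Otherwise, each leaf cell holds more than half of the vertices of $B$, or more than half of the ends of $\delta(B)$. The cells are disjoint, so there are exactly two leaves, one of each kind, and all other cells are light.

We may therefore assume that the tree is a path $U_1,\dots,U_L$, possibly with $L=1$, and that the cells $Z_i$ with $1<i<L$ are light. Let $\lambda_i=\partial(Z_1\cup\dots\cup Z_i)$.

**Step 3: Cores.** Fix $i$. Let $Z^-$ and $Z^+$ be the unions of the cells before and after $Z_i$, and let $X=Z^-\cup Z^+$. By a minimum cut computation, choose $Q=Q_i$ with $U_i\subseteq Q\subseteq Z_i$ to minimize
$$g(Q)=w(Q,Z_i\setminus Q)+\tfrac12\,w(Q,X).$$
Let $D=Z_i\setminus Q$. Comparing $Q$ with $Q\setminus Y$ and with $Q\cup Y$ gives
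$$w(Y,D)+\tfrac12w(Y,X)\le w(Y,Q\setminus Y)\qquad\text{for }Y\subseteq Q\setminus U_i,\tag4$$
$$w(Y,Q)\le w(Y,D\setminus Y)+\tfrac12w(Y,X)\qquad\text{for }Y\subseteq D.\tag5$$

By (4), every $Y\subseteq Q\setminus U_i$ has $\partial(Y)\le3w(Y,Q\setminus Y)$. With (3), this gives $\mathrm{vol}(Y)\le(9/\varepsilon)\,w(Y,Q\setminus Y)$. By the max-flow min-cut theorem, the edge-ends at $Q\setminus U_i$ can be sent to $U_i$ inside $H[Q]$ with congestion $9/\varepsilon$. Deliver each unit to the edge-end by which it enters $U_i$. Then (R2) gives **(T1)**.

Now let $\ell=w(D,Z^-)$, $r=w(D,Z^+)$ and $t_i=\ell+r+w(Z^-,Z^+)$.

**Claim 16.** *If $i\in\{1,L\}$, then $t_i=0$. If $1<i<L$ and $t_i>\frac14\min(\lambda_{i-1},\lambda_i)$, then $Q$ is a cap.*

**Proof.** For a partition $D=D^-\cup D^+$, let
$$b=w(D^-,D^+)+w(D^-,Z^+)+w(D^+,Z^-).$$
If $i>1$, the set $Z^-$ defines a minimum $U_{i-1}$–$U_i$ cut, so adding $D^-$ to it cannot make the cut smaller. That is,
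$$w(D^-,Z^-)\le w(D^-,Q)+w(D^-,D^+)+w(D^-,Z^+).$$
Hence $\ell\le w(D^-,Q)+b$, which is also trivially true for $i=1$. Symmetrically, $r\le w(D^+,Q)+b$. By (5), $w(D,Q)\le(\ell+r)/2$. Therefore
$$b\ge(\ell+r)/4\quad\text{for every partition of }D.\tag6$$
If $Z^-$ or $Z^+$ is empty, some partition has $b=0$, and so $t_i=0$.

Now let $1<i<L$. By (6) and Menger's theorem, there are at least $t_i/4$ edge-disjoint paths from $Z^-$ to $Z^+$ whose inner vertices lie in $D$. Extend them inside $Z^-$ and $Z^+$ by the paths from Step 2. This gives at least $t_i/4$ edge-disjoint $U_{i-1}$–$U_{i+1}$ paths in $H'\setminus Q$.

By (5) and the max-flow min-cut theorem, the edges between $Q$ and $D$ can each send one unit through $D$ to $X$, with congestion 1. So all tokens of $\delta_H(Q)$ reach $X$, with at most one unit on each edge entering $X$. Continue along the paths from Step 2. At most $\lambda_{i-1}$ units arrive at $U_{i-1}$, and at most $\lambda_i$ at $U_{i+1}$.

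Send the smaller of the two amounts to the other pole, along the $t_i/4$ paths. This adds congestion at most 16. Thus $Q$ has an outer $O(1)$-router in $H'$.

Finally, $Q\subseteq Z_i$ is light, and
$$\partial(Q)\le2g(Q)\le2g(U_i)\le2\partial(U_i)\le2\varepsilon\,\mathrm{vol}(Q).$$
So $Q$ is a cap. ∎

**Step 4: Tameness.** Suppose Claim 16 yields no cap. An edge of the $i$th cut that does not join $Q_i$ to $Q_{i+1}$ is counted in $t_i$ or in $t_{i+1}$. Both are at most $\lambda_i/4$, so $w(Q_i,Q_{i+1})\ge\lambda_i/2$.

If $B\ne V$, add $x_B$ to the first cell $Z_j$ such that $Z_1\cup\dots\cup Z_j$ holds at least half of the ends of $\delta(B)$. The $i$th cut then gains the edges of $\delta(B)$ on whichever of its sides has fewer. By (R1), there are at most $K_{\rm in}\lambda_i$ of these. This gives **(T2)**.

By (3) and the max-flow min-cut theorem, the vertices of $H$ outside the cores can send their degrees to the cores with congestion $3/\varepsilon$. The vertex $x_B$ sends one unit along each of its edges, which at most doubles these supplies. This gives **(T3)** and completes the proof of Lemma 15. ∎

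## Appendix B: Proof of Theorem 5

We use weighted graphs, where a crossing costs the product of the weights of its two edges. Replacing each edge of integer weight $W$ by $W$ parallel paths of length 2 gives an equivalent simple graph. Drawings can be converted efficiently in both directions without increasing the cost [Cab13].

Let $J$ be a graph with vertices $1,\dots,N$ and $M$ edges, and let $\mu$ be its Min UnCut value. We may assume $\mu\ge1$, since bipartite graphs are easy to recognize. Set $W=M^2$ and build the following graph.

- Take a cycle $C=a_1b_1c_1d_1\cdots a_Nb_Nc_Nd_N$.
- For each $i$, add a vertex $y_i$ adjacent to $a_i$ and $c_i$, and a vertex $z_i$ adjacent to $b_i$ and $d_i$. These edges and those of $C$ are *heavy*, with weight $W$.
- For each edge $ij$ of $J$ with $i<j$, add an edge $y_iz_j$ of weight 1.

Given an optimal bipartition, draw $C$ as a circle. Put $y_i$ inside and $z_i$ outside, or the reverse, according to the side of $i$. Draw their heavy edges close to $C$, so that no two heavy edges cross.

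The vertices $y_i$ and $z_j$ are on the same side of $C$ exactly when $ij$ is cut. In that case we draw $y_iz_j$ without crossing a heavy edge. Otherwise we let it cross only the heavy edge $d_Na_1$. Drawing these edges as chords of the two large faces, any two of them cross at most twice. The total cost is at most $W\mu+M^2\le2W\mu$.

Conversely, take any drawing, of cost $X$. If $X\ge W^2$, every bipartition leaves at most $M\le X/W$ edges uncut. Otherwise no two heavy edges cross. The paths $a_iy_ic_i$ and $b_iz_id_i$ have alternating ends on $C$, so $y_i$ and $z_i$ lie on opposite sides of $C$.

Assign each $i$ to the side of $y_i$. For every uncut edge $ij$, the edge $y_iz_j$ must cross $C$, at cost $W$. So again at most $X/W$ edges are uncut. An $\alpha$-approximate drawing has $X\le2\alpha W\mu$, and therefore gives a bipartition with at most $2\alpha\mu$ uncut edges. ∎
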